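\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bs}{Bs}

\title[Canonical divisors in large characteristic]{Canonical divisors and algebraic fiber spaces in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in characteristic larger than a constant depending only on the dimension, every normal projective variety whose canonical divisor is not pseudo-effective is separably uniruled. We also prove a form of Miyaoka's generic semipositivity theorem for the varieties that are not separably uniruled. As an application, Iitaka's inequality holds in these characteristics for separable fiber spaces over varieties of general type whose generic fibers have big or semi-ample canonical divisors. No condition is imposed on the singularities of the geometric generic fiber, and the base may be uniruled.
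\end{abstract}
\maketitle

\section{Introduction}
Iitaka's conjecture predicts that a fiber space $f:X\to Y$ between smooth projective varieties, with generic fiber $X_\eta$, satisfies
\begin{equation}
\kappa(X)\ge\kappa(X_\eta)+\kappa(Y). \tag{I}\label{I}
\end{equation}
In characteristic zero, Nakayama \cite{Nak04} proved a version for the numerical Kodaira dimension $\kappa_\sigma$, and a proof of \eqref{I} has recently appeared in \cite{Ope26}.

In characteristic $p>0$, the geometric generic fiber $X_{\overline\eta}$ can be very singular. Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ21} used this to construct, for every $p$, fiber spaces between normal varieties that violate \eqref{I}. Their bases are uniruled. Accordingly, positive results in higher dimensions restrict either $X_{\overline\eta}$ or the rational curves on $Y$. Ejiri \cite{Eji22} proved Nakayama's inequality when $X_{\overline\eta}$ is $F$-pure with nef canonical divisor. He also proved \eqref{I} when, in addition, $K_X$ is semi-ample, or $K_X$ is $f$-semi-ample and $Y$ is of general type. Patakfalvi \cite{Pat25} proved \eqref{I} when $K_Y$ and $K_{X_\eta}$ are big and $X_{\overline\eta}$ is integral and not uniruled.

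The construction in \cite{CEKZ21} uses fiber powers whose dimension grows with $p$. This suggests asking what happens when $p$ is large compared with the dimension. The first obstacle is a basic one. In characteristic zero, a smooth projective variety has pseudo-effective canonical divisor exactly when it is not uniruled \cite{BDPP13}. In characteristic $p$, bend and break \cite{MM86} still gives rational curves, but the family may be inseparable, and such families also exist on varieties of general type. Our main theorem removes this obstacle. We work over an algebraically closed field $k$ of characteristic $p>0$.

\begin{thm}[Theorem~\ref{main}]\label{A}
For every $n\ge1$ there is an integer $c=c(n)$ with the following property. Let $X$ be a normal projective variety of dimension $n$ in characteristic $p>c$ that is not separably uniruled. Then
\begin{enumerate}
\item $K_X$ is pseudo-effective, and
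\item $cK_X+K_\cF$ is pseudo-effective for every foliation $\cF\subseteq T_X$.
\end{enumerate}
\end{thm}

Thus, for $p>c(n)$, a smooth projective $n$-fold has pseudo-effective canonical divisor if and only if it has no free rational curve, and every normal Fano $n$-fold is separably uniruled. The constant involves no degree, volume or index, so the theorem concerns an unbounded class of varieties. Some lower bound on $p$ is necessary: Koll\'ar \cite{Kol95} constructed singular Fano varieties that are not separably uniruled in every characteristic.

Part~(2) is an analog of theorems of Miyaoka \cite{Miy87} and Campana--P\u aun \cite{CP19}. The term $cK_X$ cannot be omitted, even for non-uniruled surfaces \cite[\S5]{Lan19}. It has the following consequence.

\begin{cor}[Corollary~\ref{stab}]\label{B}
Let $X$ be a smooth projective $n$-fold with $K_X\equiv0$, and let $p>c(n)$. Then $T_X$ is strongly semistable with respect to every ample divisor $H$. If $n\ge2$, then $c_2(X)\cdot H^{n-2}\ge0$.
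\end{cor}

For varieties that are not uniruled, this is due to Langer \cite{Lan15}. We now return to fiber spaces.

\begin{thm}[Theorem~\ref{iitaka}]\label{C}
Let $f:X\to Y$ be a separable morphism between smooth projective varieties with $f_*\cO_X=\cO_Y$. Suppose that $p>c=c(\dim X)$.
\begin{enumerate}
\item If $K_Y$ and $K_{X_\eta}$ are pseudo-effective, then so is $(c+1)K_X-f^*K_Y$, and $\kappa_\sigma(X)\ge\kappa_\sigma(Y)$.
\item If $K_X$ is nef, or if $Y$ is of general type and $K_{X_\eta}$ is nef, then
$$\kappa_\sigma(X)\ge\kappa_\sigma(X_\eta)+\kappa_\sigma(Y).$$
\item If $K_X$ is semi-ample, or if $Y$ is of general type and $K_{X_\eta}$ is big or semi-ample, then \eqref{I} holds.
\end{enumerate}
\end{thm}

In large characteristic, this replaces the hypotheses on $X_{\overline\eta}$ in \cite[Corollary~1.4, Theorem~1.5]{Eji22} and \cite{Pat25} by separability. We do not prove \eqref{I} for all separable fiber spaces, and our constant $c(n)$ is not explicit.

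Here is an outline of the proof of Theorem~\ref{A}. If the conclusion fails, we obtain a divisor $P$ on the boundary of the pseudo-effective cone, and we measure the size of divisors modulo $P$. For this measure, $K_X$ is small and the Seshadri constant is bounded. A gap between successive Seshadri-type constants then gives a separable fibration $X\dashrightarrow Z$ whose generic fiber is birational to a member $W$ of a bounded family over $\mathbb Z$. Theorems from characteristic zero apply to $W$. If $W$ is not separably uniruled, they give curves on which $P$ has degree both zero and positive.

The gap argument goes back to Ein--K\"uchle--Lazarsfeld \cite{EKL95}; see also \cite{HK03,AI20}. Their differentiation in the parameter direction fails in characteristic $p$. We differentiate along $X$ instead, as in the zero estimates of transcendence theory \cite{Phi86}, and the resulting poles are controlled because $K_X$ is small. The use of adjoint systems to obtain bounded subvarieties follows the strategy of \cite{HMX14,Bir19}. Our uses of the Frobenius trace are adapted from \cite{MS14,Pat14,Eji17,Eji22}. Resolution of singularities and minimal models are used only in characteristic zero.

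Section~\ref{s2} fixes the terminology. Section~\ref{s3} treats jets and proves the zero estimate, and Section~\ref{s4} constructs the fibration. Section~\ref{s5} collects what we need about its fibers. Theorem~\ref{A} is proved in Section~\ref{s6}, and Theorem~\ref{C} in Section~\ref{s7}.

\section{Definitions and notation}\label{s2}
Let $X$ be a normal projective variety of dimension $n$ over $k$. A \emph{divisor} is a Weil divisor with integer coefficients. For an $\mathbb R$-divisor $D$, put
$$\Gamma(D):=\{u\in k(X)^\times\mid \operatorname{div}u+D\ge0\}\cup\{0\}.$$
We call $D$ \emph{big} if $D\sim_{\mathbb Q}A+E$ with $A$ an ample $\mathbb Q$-divisor and $E\ge0$. We call it \emph{pseudo-effective} if $D+A$ is big for every ample $\mathbb Q$-divisor $A$. Bigness is an open condition on the coefficients. If $D$ is big, then $\Gamma(qD+D')\ne0$ for any $D'$ and all $q\gg0$. We define $\kappa_\sigma$ as in \cite[\S2]{Eji22}.

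We say that $X$ is \emph{separably uniruled} if there is a separable dominant map $T\times\mathbb P^1\dashrightarrow X$ with $\dim T=n-1$. This holds if a smooth birational model of $X$ contains a free rational curve. The converse holds when $X$ is smooth \cite[II.3.5, IV.1.9]{Kol96}.

A \emph{foliation} is a saturated subsheaf $\cF\subseteq T_X$ closed under brackets and $p$-th powers, and $K_\cF:=-c_1(\cF)$. The pullback of $K_{X/\cF}$ to $X$ is $K_X+(p-1)K_\cF$ \cite{Eke87}.

A dominant map $g:X\dashrightarrow Z$ to a normal projective variety is \emph{adapted} if each prime divisor of $X$ dominates $Z$ or a prime divisor of $Z$. This can be arranged by extracting finitely many divisors over $Z$. Then $g^*$ is defined on all $\mathbb R$-divisors, and it preserves effectivity, linear equivalence and pseudo-effectivity. With $d=n-\dim Z$, put
$$\vol_g(D):=\limsup_{q\to\infty}\frac{d!}{q^d}\dim_{k(Z)}\big(k(Z)\cdot\Gamma(qD)\big).$$

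Fix an algebraically closed field $\Bbbk$ of infinite transcendence degree over $k$, and put $\mathcal A:=k(X)\otimes_k\Bbbk$. \emph{Divisors on $X$ are always defined over $k$}, so that $\Gamma(D)_\Bbbk\subset\mathcal A$. A point $x\in X(\Bbbk)$ is \emph{very general} if it lies over the generic point of $X$. Its local ring $(\cO_x,\fm_x)$ on $X_\Bbbk$ is a regular localization of $\mathcal A$, in which all elements of $k(X)^\times$ are units. Very general points are conjugate under $\operatorname{Aut}(\Bbbk/k)$, and they are dense in every subvariety that contains one.

Let $N$ be a divisor and $q=p^e$. The trace $F^e_*\cO(K_X+qN)\to\cO(K_X+N)$ is surjective on the smooth locus. Hence, for $x$ very general and any ideal $\mathfrak q\subset\cO_x$,
\begin{equation}\label{trace}
\Gamma(K_X+qN)_\Bbbk\twoheadrightarrow\cO_x/\mathfrak q^{[q]}
\quad\Longrightarrow\quad
\Gamma(K_X+N)_\Bbbk\twoheadrightarrow\cO_x/\mathfrak q .
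\end{equation}

\begin{defn}
A \emph{gauge} on $X$ assigns a real number $\|D\|\ge0$ to each $\mathbb R$-divisor $D$, subject to the following conditions.
\begin{itemize}
\item[(G1)] $\|D+D'\|\le\|D\|+\|D'\|$, and $\|aD\|=a\|D\|$ for $a\ge0$.
\item[(G2)] $\|D\|=0$ if $-D$ is pseudo-effective.
\item[(G3)] If $\|D_1\|,\dots,\|D_r\|<1$, then there is a big divisor $L$ with $\|L\|\le2$ such that every $L-D_i$ is big.
\end{itemize}
\end{defn}

Thus $\|D\|\le\|D'\|$ whenever $D'-D$ is pseudo-effective. The point of (G3) is that $L$ has integer coefficients. A gauge divided by a positive integer is again a gauge.

\begin{defn}
Fix a gauge and a very general point $x$. For $u\in\mathcal A$, put
$$\deg u:=\inf\{\|D\|\mid u\in\Gamma(D)_\Bbbk\}.$$
For $\lambda>0$, let $\Bs_\lambda(x)\subseteq X_\Bbbk$ be the closure of the common zero set in $\operatorname{Spec}\mathcal A$ of all $u$ with $\ord_xu>\lambda\deg u$. Let $\delta(\lambda)$ be its dimension at $x$. The gauge is \emph{normalized} if
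$$\|K_X\|\le1,\qquad \delta(8n)=0,\qquad \delta(17n)>0.$$
A proper ideal $I\subset\cO_x$ is \emph{$\mu$-cut} if $I=\sqrt{(u_1,\dots,u_r)}$ for some $u_i\in\mathcal A\cap I^{a_i}$ with $a_i>\mu\deg u_i$.
\end{defn}

The set $\Bs_\lambda(x)$ grows with $\lambda$. The number $\delta(\lambda)$ is independent of $x$ and vanishes for small $\lambda$. It vanishes if and only if $\fm_x$ is $\lambda$-cut.

\begin{lem}\label{linear}
For every gauge there are a linear form $\alpha$ on $\mathbb R$-divisors and a constant $a$ such that $\|T\|\le\alpha(T)\le a\|T\|$ for all $T\ge0$.
\end{lem}
\begin{proof}
The seminorm $|D|:=\max(\|D\|,\|{-D}\|)$ agrees with the gauge on effective divisors. Take a smooth projective alteration of $X$ \cite{dJ96}. Push-forward is surjective on $\mathbb R$-divisors and sends numerically trivial ones to pseudo-effective ones. So the normed space defined by $|\cdot|$ has finite dimension. In this space, the closure of the effective cone satisfies $|T|\le|T+T'|$, and hence contains no line. Let $\alpha$ be a large multiple of a linear form that is positive on its nonzero elements.
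\end{proof}

\section{Jets at very general points}\label{s3}
In this section, $x$ is a very general point of $X$ and $\mu$ is a positive integer.

\begin{lem}\label{filt}
Let $L$ be a big divisor and $I\subset\cO_x$ a proper ideal. Suppose that $I=\sqrt{(u_1,\dots,u_r)}$ with $u_i\in\Gamma(mL)_\Bbbk\cap I^a$ and $a>\mu m>0$. Then for every divisor $D$ and all $q\gg0$ there are $v_1,\dots,v_t\in\Gamma(qL+D)_\Bbbk$ such that the ideals $J_i:=(v_i,\dots,v_t)+I^{\mu q}$ satisfy
$$J_1=\cO_x\quad\text{and}\quad IJ_i\subseteq J_{i+1}\qquad(1\le i\le t).$$
In particular, if $I=\fm_x$, then $\Gamma(qL+D)_\Bbbk$ surjects onto $\cO_x/\fm_x^{\mu q}$.

If $I$ is $\mu$-cut for some gauge, then the hypothesis holds for some $L$ with $\|L\|\le2$.
\end{lem}
\begin{proof}
Choose generators $z_j\in\mathcal A$ of $I$ and an integer $s$ with $I^s\subseteq(u_1,\dots,u_r)$. Put $l=\lceil\mu q/a\rceil$. The monomials $u^\beta z^\alpha$ with $|\beta|<l$ and $|\alpha|<s$, ordered lexicographically by $(|\beta|,|\alpha|)$, give ideals $J_i$ as required. Since $q-lm\to\infty$ and $L$ is big, we can multiply each monomial by an element of $k(X)^\times$ so that it lies in $\Gamma(qL+D)_\Bbbk$.

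Now let $I$ be $\mu$-cut. After replacing the $u_i$ by powers, we have $u_i\in I^a\cap\Gamma(D_i)_\Bbbk$ and $\|D_i\|<m<a/\mu$ for some integers $a,m$. Apply (G3) to the $D_i/m$. For $j\gg0$, multiply $u_i^j$ by a nonzero element of $\Gamma(j(mL-D_i))$. The products lie in $\Gamma(jmL)_\Bbbk\cap I^{ja}$.
\end{proof}

\begin{lem}\label{real}
Let $L$ be a divisor such that $\Gamma(qL)_\Bbbk$ surjects onto $\cO_x/\fm_x^{\mu q}$ for $q\gg0$. Then
$$K_X+(p-1)K_\cF+\tfrac{2np}{\mu}L$$
is pseudo-effective for every foliation $\cF$. In particular, so is $K_X+\frac{2n}\mu L$.
\end{lem}
\begin{proof}
Let $\rho:X\to X''$ be the composite of $X\to X/\cF$ and the $e$-th Frobenius, where $q=p^e\gg0$. Its relative canonical divisor is
$$K_\rho=K_X-q(K_X+(p-1)K_\cF).$$
Put $M=\lceil npq/\mu\rceil L$. The ideal of the fiber of $\rho$ through $x$ contains $\fm_x^{npq}$. So $\rho_*\cO(M)$ is generically globally generated, and its determinant is effective. Duality gives $2c_1(\rho_*\cO_X)=-\rho_*K_\rho$, and hence $2c_1(\rho_*\cO(M))=\rho_*(2M-K_\rho)$. As $\rho$ is purely inseparable, $\rho^*\rho_*$ is multiplication by $\deg\rho$. Thus a multiple of $2M-K_\rho$ is linearly equivalent to an effective divisor. Divide by $q$ and let $e\to\infty$. The last assertion is the case $\cF=T_X$.
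\end{proof}

For the rest of this section, fix a normalized gauge.

\begin{lem}\label{adj}
Let $I\subset\cO_x$ be $\mu$-cut, with $\mu>n$ and $\cO_x/I$ regular. Then there is a divisor $H\ge0$ with $\|H\|\le5$ such that
$$\Gamma(H)_\Bbbk\to\cO_x/(J+\fm_x^{\mu-n})$$
is surjective for every ideal $J$ with $J+I=\fm_x$. Moreover, $\Gamma(H+N)\ne0$ for every big divisor $N$.
\end{lem}
\begin{proof}
Let $L$ and $L'$ be given by Lemma~\ref{filt} for $I$ and for the $8n$-cut ideal $\fm_x$. Let $q=p^e\gg0$, and take $v_i\in\Gamma(qL+K_X)_\Bbbk$ as in that lemma. The space $S=\Gamma(qL')_\Bbbk$ surjects onto $\cO_x/(J^{[q]}+I)$, so $J_i\subseteq Sv_i+J^{[q]}+J_{i+1}$. Hence $\sum Sv_i$ surjects onto $\cO_x/(J^{[q]}+I^{\mu q})$. Since $I$ has at most $n$ generators,
$$J^{[q]}+I^{\mu q}\subseteq(J+I^{\mu-n})^{[q]}=(J+\fm_x^{\mu-n})^{[q]}.$$
By \eqref{trace}, an effective divisor $H\sim K_X+L+L'$ exists and has the first property. For the second, multiply by a nonzero element of $\Gamma(qN)$ before applying \eqref{trace}.
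\end{proof}

Applying Lemma~\ref{adj} to $\fm_x$, we fix a divisor $H_0\ge0$ with $\|H_0\|\le5$ and a separating transcendence basis $t_1,\dots,t_n\in\Gamma(H_0)$ of $k(X)$. Let $\partial^{(\alpha)}$ be the Hasse derivatives with respect to $t$.

\begin{lem}\label{deriv}
Take $K_X=\operatorname{div}(dt_1\wedge\dots\wedge dt_n)$, and let $L\ge H_0$ be a divisor. Then
$$\partial^{(\alpha)}\Gamma(mL)\subseteq\Gamma\big(mL+2|\alpha|(K_X+2nL)\big)\qquad\text{for all }m\ge0\text{ and all }\alpha.$$
\end{lem}
\begin{proof}
Let $\cO$ be the local ring of a prime divisor, $w_1,\dots,w_n\in\cO$ \'etale coordinates, and $h$ an equation of $L$. Substituting $w+h^2\xi$ for $w$ defines a homomorphism $\phi:k(X)\to k(X)[[\xi]]$ with $\phi(u)\in u+h^2(\xi)\cO[[\xi]]$ for $u\in\cO$. Hence $\phi(h^{-m}\cO)\subseteq h^{-m}\cO[[\xi]]$, and $\phi(t)-t$ has coefficients in $\cO$. Its linear part is $G=h^2\,\partial t/\partial w$, and $r=\det G$ is an equation of $K_X+2nL$.

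Put $\xi=r\xi'$. The equation $\phi(t)-t=r^2\tau$ becomes
$$\xi'+\operatorname{adj}(G)\,Q(\xi')=\operatorname{adj}(G)\,\tau,$$
where $Q$ has coefficients in $\cO$ and order at least two. It has a solution $\xi'$ with entries in $(\tau)\cO[[\tau]]$. After this substitution $\phi$ sends $t$ to $t+r^2\tau$, so it is the map $u\mapsto\sum_\alpha r^{2|\alpha|}(\partial^{(\alpha)}u)\tau^\alpha$. Therefore $r^{2|\alpha|}\partial^{(\alpha)}u\in h^{-m}\cO$ for $u\in h^{-m}\cO$.
\end{proof}

\begin{lem}[Zero estimate]\label{zero}
Put $C:=51n$. Let $\lambda\ge1$, and let $V$ be an irreducible component of $\Bs_\lambda(x)$. Then every nonzero $u\in\mathcal A$ satisfies
$$\ord_xu\le C\lambda\,(\deg u+\ord_Vu).$$
\end{lem}
\begin{proof}
Let $a>\deg u$ be rational, and choose $D$ with $u\in\Gamma(D)_\Bbbk$ and $\|D\|<a$. Apply (G3) to $D/a$ to get $L_1$. By Lemma~\ref{adj}, there is a divisor $L\sim L_1+2H_0$ with $L\ge H_0$. Then $\|L\|\le12$ and $aL-D$ is big. So, for some $j$ with $ja\in\mathbb Z_{>0}$, a $k(X)^\times$-multiple $v$ of $u^j$ lies in $\Gamma(jaL)_\Bbbk$.

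Expanding at a very general point of $V$ where $v$ has its generic order, we find $\alpha$ with $|\alpha|=j\ord_Vu$ such that $\partial^{(\alpha)}v$ does not vanish on $V$. The definition of $\Bs_\lambda(x)$ and Lemma~\ref{deriv} give
$$j\ord_xu-|\alpha|\le\ord_x\partial^{(\alpha)}v\le\lambda\deg\partial^{(\alpha)}v\le\lambda\,(12ja+50n|\alpha|).$$
Divide by $j$ and let $a\to\deg u$.
\end{proof}

\section{Fibrations with bounded fibers}\label{s4}

\begin{thm}\label{fib}
Given $n$ and a function $\psi:\mathbb Z_{>0}\to\mathbb R_{>0}$, there is an integer $b_0$ with the following property. Let $X$ be a normal projective $n$-fold in characteristic $p>b_0$ with a normalized gauge. Then there are a positive integer $b\le b_0$ and an adapted map $g:X\dashrightarrow Z$ such that $k(X)/k(Z)$ is a regular extension of transcendence degree $d\ge1$ and
\begin{enumerate}
\item $\vol_g(D)\le b\|D\|^d$ for every $\mathbb R$-divisor $D$;
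\item $\Gamma(D_0)$ contains a transcendence basis of $k(Z)$ for some divisor $D_0\ge0$ with $\|D_0\|\le b$;
\item $\|{-g^*K_Z}\|\le\psi(b)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $17n\le\lambda<\Lambda$ be integers with $\delta(\lambda)=\delta(\Lambda)=:d$. In this proof, \emph{bounded} means bounded in terms of $n$ and $\lambda$, independently of $\Lambda$. We prove the assertions with a bounded $b$, provided that $p$ exceeds a bounded number and $\Lambda$ is large in terms of $n,\lambda,\psi$. This suffices. Indeed, fix a sufficiently fast growing sequence $17n=\lambda_0<\dots<\lambda_n$. Since $1\le\delta(\lambda_0)\le\dots\le\delta(\lambda_n)\le n$, two consecutive values agree.

\smallskip\noindent\emph{Step 1: the subvariety $V$.}
Let $x'$ be very general, and let $V\ni x'$ be a $d$-dimensional component of $\Bs_\lambda(x')$. It is also a component of $\Bs_\Lambda(x')$. Choose finitely many equations $u_i$ of $\Bs_\Lambda(x')$ with $\ord_{x'}u_i>\Lambda\deg u_i$. By Lemma~\ref{zero},
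$$\ord_Vu_i>\mu\deg u_i,\qquad\text{where }\mu:=\lfloor\Lambda/(C\lambda)\rfloor-1\ge\lambda.$$
Let $x\in V$ be generic over a finitely generated extension of $k$ over which $V$ and the $u_i$ are defined. Then $x$ is very general, $V$ is smooth at $x$, and the ideal $I\subset\cO_x$ of $V$ is $\mu$-cut by the $u_i$. The $u_i$ vanish on $\Bs_\lambda(x)$, which has dimension $d$ at $x$. Hence $\Bs_\lambda(x)=V$ near $x$.

\smallskip\noindent\emph{Step 2: the volume bound.}
Let $a>\|D\|$, let $j\gg0$, and put $q=\lceil aj\rceil$. Choose a subspace $S\subseteq\Gamma(jD)_\Bbbk$ that maps isomorphically onto $\Gamma(jD)_\Bbbk|_V$. Apply Lemma~\ref{filt} to the $1$-cut ideal $I$ to get $v_i\in\Gamma(qL)_\Bbbk$ with $\|L\|\le2$. At the generic point of $V$, exactly $\binom{q-1+n-d}{n-d}$ of the cyclic modules $J_i/J_{i+1}$ are nonzero. The sum of the corresponding spaces $Sv_i$ is direct, and its nonzero elements have degree at most $3q$ and order less than $q$ along $V$. By Lemma~\ref{zero}, they have order at most $4C\lambda q$ at $x$. Thus
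$$\binom{q-1+n-d}{n-d}\dim S\le(4C\lambda q+1)^n,$$
and so $\dim S\le n!\,(5C\lambda)^nq^d$. This gives (1) once we know that $V$ is the fiber of $g$ through $x$. If $d=n$, we take $Z$ to be a point and are done. Assume from now on that $d<n$.

\smallskip\noindent\emph{Step 3: separability.}
Take $H$ as in Lemma~\ref{adj} for $I$. For an integer $l>5\lambda$ with $l^n<\mu-n$, put
$$U_l:=\{u\in\Gamma(H)_\Bbbk\mid\ord_xu\ge l\}.$$
This subspace is defined over $k(x)$, has codimension at most $l^n$, and vanishes on $V$. Let $J$ be generated by $d$ elements, with $J+I=\fm_x$. By Lemma~\ref{adj}, the ideal $(U_l)+J+\fm_x^{\mu-n}$ has colength at most $l^n<\mu-n$. Nakayama's lemma then gives
\begin{equation}\label{len}
\dim_\Bbbk\cO_x/((U_l)+J)\le l^n.
\end{equation}
So the zero scheme of $U_l$ has dimension $d$ at $x$, and it has multiplicity at most $l^n$ along $V$.

Take $l=5\lambda+1$, put $\rho:=l^n$, and assume $p>\rho$. Being the only component of $\Bs_\lambda(x)$ through $x$, the variety $V$ is stable under $\operatorname{Aut}(\Bbbk/k(x))$. The corresponding reduced $k(x)$-scheme has multiplicity $p^s$ over $\Bbbk$ for some $s\ge0$, and $p^s\le\rho$. Hence $s=0$, and $V$ is defined over $k(x)$.

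Let $\mathbb K\subseteq k(x)$ be the smallest field of definition of $V$ containing $k$. Since $x$ is generic on $V$ over $\mathbb K$, the field $k(x)$ is the function field of $V$ over $\mathbb K$. It is therefore a regular extension of $\mathbb K$. Identify $k(x)$ with $k(X)$, and choose an adapted map $g:X\dashrightarrow Z$ with $k(Z)=\mathbb K$. Then $V$ is the fiber over $z:=g(x)$, and (1) follows.

\smallskip\noindent\emph{Step 4: vertical vector fields.}
Define the \emph{height} of $u\in k(X)$ as the gauge of its polar divisor. Field operations preserve boundedness of heights, and so do the $\partial/\partial t_i$, by Lemma~\ref{deriv}. We claim that $\operatorname{Der}_{\mathbb K}k(X)$ has a basis $\xi_1,\dots,\xi_d$ whose coefficients with respect to the $\partial/\partial t_i$ have bounded height.

A nonzero vector $\theta\in T_xX_\Bbbk$ is tangent to $V$ if and only if the following holds:
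\begin{itemize}
\item[$(*)$] there is an arc $\cO_x\to\Bbbk[s]/(s^{\rho+1})$ with tangent vector $\theta$ whose restriction to $\Gamma(H)_\Bbbk$ is not surjective.
\end{itemize}
Indeed, if $\theta\in T_xV$, take an arc in $V$ and use $\dim\Gamma(H)_\Bbbk|_V\le\rho$. If $\theta\notin T_xV$, then the kernel $J$ of any such arc satisfies $J+I=\fm_x$, and Lemma~\ref{adj} gives surjectivity.

Choose $\binom{n+\rho}{n}$ elements of $\Gamma(H)$ whose $\rho$-jets at $x$ span those of $\Gamma(H)_\Bbbk$. Let $w$ be the matrix of their derivatives $\partial^{(\alpha)}$ with $|\alpha|\le\rho$. Its entries have bounded height by Lemma~\ref{deriv}. Condition $(*)$ depends only on $w$ and $\theta$. Consider all pairs $(w,\Pi)$ in which $\Pi$ is a $d$-plane whose nonzero vectors are exactly the solutions of $(*)$. By Chevalley's theorem, they form a constructible set over $\mathbb Z$ that depends only on $n,d,\rho$. Its projection to the $w$-space is injective on geometric points.

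In characteristic zero, an injective morphism of varieties is birational onto its image. By Noetherian induction, outside finitely many characteristics, a basis of $\Pi$ is therefore given by one of finitely many tuples of rational functions in $w$ with integer coefficients. This proves the claim.

\smallskip\noindent\emph{Step 5: functions on $Z$.}
Choose a $\mathbb K$-basis $e_1,\dots,e_r\in\Gamma(H)$ of $\mathbb K\cdot\Gamma(H)$, where $r\le\rho$. For $u\in\Gamma(H)$, write $u=\sum a_i(u)e_i$ with $a_i(u)\in\mathbb K$.

The map on $V$ given by $\Gamma(H+H_0)$ is unramified at $x$, and its image has bounded degree by (1). By B\'ezout's theorem, nonzero elements of $\Gamma(H)_\Bbbk|_V$ have bounded order at $x$. We may assume that $p$ exceeds this bound. Then there are monomials $\xi^{\alpha_1},\dots,\xi^{\alpha_r}$ of bounded order with $\det(\xi^{\alpha_j}e_i)\ne0$. Apply Cramer's rule to the equations
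$$\xi^{\alpha_j}u=\sum_ia_i(u)\,\xi^{\alpha_j}e_i.$$
It shows that each $a_i$ is the restriction of a differential operator of bounded order whose coefficients have bounded height. By Lemma~\ref{deriv}, all the $a_i(u)$ lie in $\Gamma(D_0)$ for a single divisor $D_0\ge0$ of bounded gauge. Let $H_Z\ge0$ be the smallest divisor on $Z$ with $a_i(u)\in\Gamma(H_Z)$ for all $i$ and $u$. Then $g^*H_Z\le D_0$. We now fix a bounded integer $b\ge\|D_0\|$ for which (1) holds.

Choose an integer $\nu$ with $2nb/\nu\le\psi(b)$, and put $l=C\lambda(\nu+6)$. For $\Lambda$ large we have $l^n<\mu-n$. By Lemma~\ref{zero}, each $u\in U_l$ has $\ord_Vu\ge\nu+1$. Extend the $a_i$ by $\Bbbk$-linearity. As $g$ is smooth at $x$ and the $e_i|_V$ are linearly independent, we get $a_i(u)\in\fm_z^{\nu+1}$ for $u\in U_l$. These functions have an isolated common zero at $z$, because the zero set of $U_l$ has dimension $d$ at $x$ by \eqref{len}. Hence the $a_i(\Gamma(H))$ define a generically finite map on $Z$. This proves (2) and shows that $H_Z$ is big. Lemmas~\ref{filt} and~\ref{real}, applied on $Z$, show that $K_Z+\frac{2n}\nu H_Z$ is pseudo-effective. Thus $\|{-g^*K_Z}\|\le2nb/\nu\le\psi(b)$.
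\end{proof}

\section{Bounded families and weak positivity}\label{s5}
In the next two lemmas, the data are parametrized by a constructible subset of a scheme of finite type over $\mathbb Z$. By Noetherian induction, it suffices to treat a dense open subset of each integral locally closed subscheme $S$ of that set. If $S$ has positive characteristic, we exclude that prime. So only the case in which $S$ dominates $\operatorname{Spec}\mathbb Z$ needs an argument. We write $A$ for the hyperplane class of $W$, and we measure degrees on $W$ by $A$.

\begin{lem}\label{res}
For every $b$ there is $b'$ with the following property. Let $\mathbb K$ be a field of characteristic $p>b'$, and let $\overline V\subseteq\mathbb P^b_{\mathbb K}$ be geometrically integral of degree at most $b$, not contained in $\{x_0=0\}$. Then there is a birational morphism $W\to\overline V$ from a smooth projective $W\subseteq\mathbb P_{\mathbb K}^{b'}$ such that $W$ and the pullback $H_W$ of $\{x_0=0\}$ have degree at most $b'$, and $|b'H_W-A|\ne\emptyset$.
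\end{lem}
\begin{proof}
Resolve the generic fiber over $S$. On the resolution, $H_W$ is big. Spread out the resolution, its embedding, and a member of $|mH_W-A|$ for some $m$.
\end{proof}

Let $W$ be smooth and projective over a field of characteristic $p$, and let $\Theta\ge0$ be a $\mathbb Q$-divisor. Put $R_j:=H^0(W,j(K_W+\Theta))$. We call $(W,\Theta)$ \emph{good} if the following hold over the algebraic closure, for some $l$ prime to $p$ with $l\Theta$ integral:
\begin{itemize}
\item $\Theta$ has multiplicity less than one at every point;
\item the ring $R=\bigoplus_{l\mid j}R_j$ is finitely generated;
\item the Frobenius trace $R_{(j-1)q+1}\to R_j$ of the pair is surjective for all large $j\in l\mathbb Z$ and all $q=p^e\equiv1\pmod l$.
\end{itemize}

\begin{lem}\label{tri}
For every $b$ there is $m_0$ with the following property. Let $W\subseteq\mathbb P^b$ be a smooth projective variety of dimension $d\ge1$ over an algebraically closed field of characteristic $p>m_0$. Let $\Sigma$ and $H$ be effective divisors on $W$. Suppose that $W,\Sigma,H$ have degree at most $b$ and that $|bH-A|\ne\emptyset$. Then one of the following holds.
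\begin{itemize}
\item[(a)] $W$ contains a free rational curve.
\item[(b)] $W$ has a dominant family of smooth projective curves $\gamma$ such that $\Sigma\cdot\gamma=0$ and $T_W|_\gamma$ has no subsheaf of positive degree.
\item[(c)] For some $m\le m_0$ and $\Theta=\frac1{2b}\Sigma+\frac1mH$, the pair $(W,\Theta)$ is good and $\vol(m(K_W+\Theta))>b$.
\end{itemize}
\end{lem}
\begin{proof}
Embed the function field of $S$ into $\mathbb C$, and consider the complex fiber $W$. We may spread out over any integral scheme of finite type that dominates $S$. If $W$ is uniruled, we obtain (a). Otherwise $K_W$ is pseudo-effective \cite{BDPP13}. Let
$$D:=K_W+\tfrac1{2b}\Sigma=P_\sigma+N_\sigma$$
be the $\sigma$-decomposition \cite[Chapter~III]{Nak04}. The pair $(W,\frac1{2b}\Sigma)$ is klt, since multiplicities are bounded by degrees.

Suppose that $P_\sigma\equiv0$. For small rational $\varepsilon>0$, a minimal model $W'$ of $D+\varepsilon A$ exists \cite{BCHM10}, and $W\dashrightarrow W'$ contracts every component of $N_\sigma$. A general complete intersection curve $\gamma\subset W'$ of high degree can be regarded as a curve in $W$ disjoint from $N_\sigma$. Then $D\cdot\gamma=0$, so $\Sigma\cdot\gamma=0$. As $W'$ is not uniruled, $\Omega_W|_\gamma$ is nef by Miyaoka's theorem \cite{Miy87}. Having no subsheaf of positive degree is an open condition in families. This gives (b).

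Suppose that $P_\sigma\not\equiv0$. Since $P_\sigma$ is a limit of movable classes,
$$\vol(mD+H)\ge\vol(mP_\sigma+A/b)\ge d\,m\,P_\sigma\cdot(A/b)^{d-1}.$$
Choose $m>2b$ so that this exceeds $b$. Then $\Theta$ has multiplicity less than one, and $(W,\Theta)$ has a log canonical model $(W^c,\Theta^c)$, which is klt \cite{BCHM10}. Spread out this model and a common resolution, so that it remains the log canonical model on every fiber. Exclude the primes dividing $2bm$ or its Cartier index. After shrinking the base, the closed fibers of $(W^c,\Theta^c)$ are $F$-pure \cite{Tak04}. By openness of $F$-purity in families \cite{PSZ18}, so are all geometric fibers of positive characteristic. On a projective $F$-pure pair of index prime to $p$, all iterated traces surject onto the sections of a large multiple of an ample divisor \cite[Corollary~2.23]{Pat14}. This gives (c).
\end{proof}

Let $g:X\dashrightarrow Z$ be adapted, and let $W$ be a smooth projective geometrically integral model of $k(X)$ over $k(Z)$. For a prime divisor $E$ on $W$, let $E_X$ be its center on $X$ if that is a divisor, and zero otherwise. Extend this notation linearly. We can choose a normal projective birational model $\pi:X'\to X$ such that $g':X'\to Z$ is a morphism and its generic fiber maps onto $W$. For a divisor $D'$ on $X'$, let $D'_W$ be its restriction to the generic fiber, pushed forward to $W$.

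The next lemma is a form of the weak positivity theorems of \cite{Pat14,Eji17}. We include the proof because our varieties are only normal.

\begin{lem}\label{wp}
Let $(W,\Theta)$ be good, and let $A_Z\ge0$ be an ample Cartier divisor on $Z$. Then, for every $s>0$,
$$\vol_g(K_X+\Theta_X-g^*K_Z+s\,g^*A_Z)\ge\vol(K_W+\Theta).$$
\end{lem}
\begin{proof}
Let $\Theta'$ be the closure in $X'$ of the strict transform of $\Theta$. For $l\mid j$, consider the sheaf
$$\mathcal R_j:=g'_*\cO(j(K_{X'}+\Theta'))\otimes\omega_Z^{-j}$$
on the smooth locus of $Z$. Its generic stalk is $R_j$, because the multiplicity bound makes $(W,\Theta)$ canonical. Since $g$ is adapted, global sections of $\mathcal R_j(aA_Z)$ belong to $\Gamma(j(K_X+\Theta_X-g^*K_Z)+ag^*A_Z)$.

Call $s>0$ \emph{admissible} if there is an integer $a_0$ such that $\mathcal R_j((\lceil sj\rceil+a_0)A_Z)$ is generically globally generated for all $j$. It suffices to find arbitrarily small admissible numbers. If $R$ is finite over the $k(Z)$-algebra generated by the global sections of $\mathcal R_i(aA_Z)$, then $a/i$ is admissible. In particular, some $s$ is admissible.

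Fix a large and divisible $j$, so that $R$ is finite over $k(Z)[R_j]$. Let $q=p^e\equiv1\pmod l$ and $j'=(j-1)q+1$. The trace of $(X',\Theta')$ gives $F^e_*(\mathcal R_{j'}\otimes\omega_Z)\to\mathcal R_j\otimes\omega_Z$. By duality we obtain the first of the maps
$$\mathcal R_{j'}\longrightarrow F^{e*}\mathcal R_j\longrightarrow\mathcal R_{qj},$$
and the second is given by $q$-th powers. At the generic point, the first map is the trace of the relative Frobenius of $(W,\Theta)$, which is surjective by assumption. So the $k(Z)$-span of the global sections of $\mathcal R_{qj}((\lceil sj'\rceil+a_0)A_Z)$ contains the $q$-th power of every element of $R_j$. Hence $(\lceil sj'\rceil+a_0)/(qj)$ is admissible. This number tends to $s(j-1)/j$ as $e\to\infty$, so the infimum of the admissible numbers is zero.
\end{proof}

\begin{lem}\label{reg}
Let $Y$ be a normal projective $n$-fold and $\varphi:Y\to\mathbb P^N$ a morphism that is generically finite onto its image. Let $M$ be the pullback of a hyperplane, and let $\Sigma$ be a reduced divisor on $Y$. Then $\Gamma(K_Y+\Sigma+(n+1)M)$ spans $k(Y)$ over $k(\varphi(Y))$, and every fixed component of this linear system is contracted by $\varphi$.
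\end{lem}
\begin{proof}
Put $\mathcal G=\varphi_*\cO(K_Y+\Sigma)$. The trace $F^e_*\cO(K_Y+\Sigma)\to\cO(K_Y+\Sigma)$ is surjective in codimension one, and $\varphi$ is finite over the points of codimension at most one of $\varphi(Y)$. So $F^e_*\mathcal G\to\mathcal G$ is surjective at those points. For $e\gg0$, the sheaf $(F^e_*\mathcal G)(n+1)$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity \cite[Lemma~3.3]{Eji22}. Both assertions follow.
\end{proof}

\section{Pseudo-effectivity of canonical divisors}\label{s6}

\begin{thm}\label{main}
Let $c$ be a sufficiently large integer, depending only on $n$. Let $X$ be a normal projective $n$-fold in characteristic $p>c$. If $K_X$ is not pseudo-effective, or if $cK_X+K_\cF$ is not pseudo-effective for some foliation $\cF$, then $X$ is separably uniruled.
\end{thm}
\begin{proof}
\emph{Step 1: the gauge.}
Let $A_X$ be ample. If $K_X$ is not pseudo-effective, put $\cF=T_X$ and $B=\tau A_X$. Otherwise put $B=cK_X+\tau A_X$. In both cases choose $\tau>0$ so that
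$$P:=B+K_\cF$$
is pseudo-effective but not big. The divisor $B$ is big. Define
$$\|D\|:=\inf\{a>0\mid aB+sP-D\text{ is big for some }s\ge0\}.$$
Conditions (G1) and (G2) are clear, and we have
$$\|P\|=0,\qquad\|K_X\|\le1/c,\qquad\|{-K_\cF}\|\ge1.$$
The last inequality holds because, if $aB+sP+K_\cF$ were big with $a<1$, then $(s+1)P$ would be big.

To check (G3), choose $s_0$ such that every $B+s_0P-D_i$ is big. By Dirichlet's approximation theorem, there are $s\ge s_0+1$ and an $\mathbb R$-divisor $E$ supported on $\operatorname{Supp}P$, with arbitrarily small coefficients, such that $sP+E$ is integral. Then
$$L:=sP+E-K_\cF=B+(s-1)P+E$$
has the required properties.

If $\delta(8n)=0$, then Lemmas~\ref{filt} and~\ref{real} give $L$ with $\|L\|\le2$ such that $K_X+(p-1)K_\cF+\frac p4L$ is pseudo-effective. This implies $p-1\le1+p/2$, which is false for $p\ge5$. So $\lambda_*:=\sup\{\lambda\mid\delta(\lambda)=0\}$ lies in $(0,8n]$. Divide the gauge by an integer $r$ with $8n<r\lambda_*\le16n$. The new gauge is normalized and still satisfies $\|P\|=0$ and $\|K_X\|\le1/c$. We use it from now on.

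\smallskip\noindent\emph{Step 2: a bounded model of the generic fiber.}
Take $g:X\dashrightarrow Z$, $b$ and $D_0$ from Theorem~\ref{fib}, for a function $\psi$ to be specified in Step~4. The integers $b_1,b_2,b_3$ below depend only on $n$ and $b$.

Apply Lemma~\ref{reg} to a model on which the moving part of $|H_0|$ is free. We obtain an effective divisor $H\sim K_X+(n+2)H_0$ such that $\Gamma(H)$ generates the field $k(X)$. It satisfies $\|H\|\le h:=5n+11$. A $k(Z)$-basis of $k(Z)\cdot\Gamma(H)$ beginning with $1$ defines a projective model $\overline V$ of $k(X)$ over $k(Z)$. This model is geometrically integral and nondegenerate, of degree at most $bh^d$, so its ambient dimension is bounded too. Lemma~\ref{res} gives $W$, $A$ and $H_W$, with a constant $b_1$.

For a divisor $E$ on $W$, put $\|E\|:=\|E_X\|$ and $\deg_AE:=E\cdot A^{d-1}$. Note that $\|H_W\|\le h$.

\smallskip\noindent\emph{Step 3: divisors of gauge zero.}
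We claim that every reduced divisor $\Delta$ on $W$ satisfies
\begin{equation}\label{red}
\deg_A\Delta\le b_2(\|\Delta\|+1).
\end{equation}
Let $s_1,\dots,s_{n-d}\in\Gamma(D_0)$ be a transcendence basis of $k(Z)$. Put $s_0=1$ and
$$U=\sum_is_i\Gamma(H)\subseteq\Gamma(H+D_0).$$
Choose $\pi:X'\to X$ as in Section~\ref{s5} so that the moving part $M$ of $U$ is free. On the generic fiber, $M$ is the pullback of $H_W$. If a prime divisor $E$ on $W$ has $E\cdot H_W^{d-1}>0$, then the ratios of elements of $U$ generate a subfield of transcendence degree $(n-d)+(d-1)$ of its residue field. So the morphism defined by $U$ does not contract the corresponding divisor of $X'$.

Let $\Delta'$ be the closure of the strict transform of $\Delta$, and put $N=K_{X'}+\Delta'+(n+1)M$. By Lemma~\ref{reg}, the system $k(Z)\cdot\Gamma(N)$ on $W$ is nonzero, and its fixed part has intersection number zero with $H_W^{d-1}$. Let $N_1$ be its moving part on a model where that is free. For $j\ge1$, the system $\Gamma(N)U^j$ is birational. Hence
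\begin{align*}
d\,j^{d-1}N_W\cdot H_W^{d-1}&\le(N_1+jH_W)^d\le\vol_g(\pi_*N+j(H+D_0))\\
&\le b\big(1+\|\Delta\|+(n+1+j)(h+b)\big)^d.
\end{align*}
The case $\Delta=0$ shows that $|K_W+(n+1)H_W|\ne\emptyset$, so $\Delta\cdot H_W^{d-1}\le N_W\cdot H_W^{d-1}$. Taking $j=\lceil\|\Delta\|\rceil+1$ gives \eqref{red} with $H_W$ in place of $A$. To pass to $A$, fix a member of $|b_1H_W-A|$. Its components have total degree at most $b_1^2$, and every other prime divisor $E$ satisfies $\deg_AE\le b_1^{d-1}E\cdot H_W^{d-1}$. This proves \eqref{red}.

By \eqref{red} and (G1), any finite set of prime divisors with $\deg_AE\ge2b_2\|E\|$ has total degree at most $2b_2$. So there are only finitely many such divisors. Let $\Sigma$ be the sum of all prime divisors on $W$ of gauge zero. Then $\deg_A\Sigma\le b_2$, and $\deg_AE/\|E\|$ is bounded above on the prime divisors outside $\Sigma$. By Lemma~\ref{linear}, there is a constant $a_X$, which may depend on $X$, such that
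\begin{equation}\label{out}
\deg_AT\le a_X\|T\|
\end{equation}
for every effective $\mathbb R$-divisor $T$ on $W$ with no component in $\Sigma$.

\smallskip\noindent\emph{Step 4: the constants.}
Put $b_3=\max\{b_1,b_2,b(h+2)^n\}$. Let $m_0(b)$ be the constant of Lemma~\ref{tri} for $b_3$, and define $\psi(b):=1/m_0(b)$. This function depends only on $n$. Let $b_0$ be given by Theorem~\ref{fib}. We require $c$ to exceed $5$, $b_0$, and the values of $b_1$ and $m_0(b)$ for all $b\le b_0$. Then the steps above are valid, and Lemma~\ref{tri} applies to $(W,\Sigma,H_W)$ over $\overline{k(Z)}$.

\smallskip\noindent\emph{Step 5: the three cases.}
Extend $W$ to a smooth projective family $\mathcal W$ over a smooth open subset of $Z$. In case (a), some closed fiber contains a free rational curve. The fiber has trivial normal bundle, so the curve is free in $\mathcal W$, and $X$ is separably uniruled. It remains to exclude the other two cases.

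In case (c), we have $\|\Theta_X\|\le h/m$, while $\|K_X\|$ and $\|{-g^*K_Z}\|$ are at most $1/m$. Lemma~\ref{wp} and Theorem~\ref{fib}(1) give, as $s\to0$,
$$\vol(m(K_W+\Theta))\le b(h+2)^d\le b_3.$$
This contradicts (c).

In case (b), let $\cF'$ be the foliation induced on $X'$, and choose $K_{\cF'}$ with $\pi_*K_{\cF'}=K_\cF$. The divisor $-(K_{\cF'})_W$ is the determinant of a subsheaf of $T_{\mathcal W}|_W$. The bundle $T_{\mathcal W}|_\gamma$ is an extension of a trivial bundle by $T_W|_\gamma$, so it has no subsheaf of positive degree. Taking $\gamma$ general, we get $(K_{\cF'})_W\cdot\gamma\ge0$. Choose a big $\mathbb R$-divisor $B'$ on $X'$ with $\pi_*B'=B$, and put $P'=B'+K_{\cF'}$. Since $B'_W$ is big and the curves $\gamma$ dominate $W$,
\begin{equation}\label{pos}
P'_W\cdot\gamma>0.
\end{equation}

On the other hand, $P+\varepsilon A_X$ is big for every $\varepsilon>0$. So there is $T'\sim_{\mathbb Q}P'+\varepsilon\pi^*A_X$ with $\pi_*T'\ge0$. Write $T'_W=T_1+T_2$, where $T_1$ is supported on $\Sigma$ and $T_2$ has no component in $\Sigma$. Every component of $T_2$ has positive gauge, and hence appears on $X$. Therefore $T_2\ge0$ and
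$$\|T_2\|\le\|\pi_*T'\|\le\varepsilon\|A_X\|.$$
By \eqref{out}, $\deg_AT_2\to0$ as $\varepsilon\to0$, so the numerical class of $T_2$ tends to zero. Also $T_1\cdot\gamma=0$, because $\Sigma\cdot\gamma=0$ and each component of $\Sigma$ has nonnegative degree on $\gamma$. Thus $P'_W\cdot\gamma=0$, contrary to \eqref{pos}.
\end{proof}

We fix such an integer $c=c(n)$ with $c\ge4n^2$. This proves Theorem~\ref{A}.

\begin{cor}\label{stab}
Let $X$ be a smooth projective $n$-fold with $K_X$ pseudo-effective, let $H$ be ample, and let $p>c$. Then
$$\mu_{\max,H}(T_X)\le c\,K_X\cdot H^{n-1}.$$
If $K_X\equiv0$, then $T_X$ is strongly semistable, and $c_2(X)\cdot H^{n-2}\ge0$ when $n\ge2$.
\end{cor}
\begin{proof}
The variety $X$ has no free rational curve, so Theorem~\ref{A} applies. Suppose that $\mu:=\mu_{\max}(T_X)>cK_X\cdot H^{n-1}$, and let $\cF$ be the maximal destabilizing subsheaf. Then
$$\mu_{\max}(\Omega_X)\le K_X\cdot H^{n-1}+(n-1)\mu\le n\mu.$$
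Let $L_{\max}(\mathcal E)$ and $L_{\min}(\mathcal E)$ be the limits of $p^{-e}\mu_{\max}(F^{e*}\mathcal E)$ and $p^{-e}\mu_{\min}(F^{e*}\mathcal E)$. For $\mathcal E$ torsion free of rank at most $n$, they differ from $\mu_{\max}(\mathcal E)$ and $\mu_{\min}(\mathcal E)$ by at most $\frac{n-1}p\max\{L_{\max}(\Omega_X),0\}$, and $L_{\min}$ is additive on tensor products modulo torsion \cite[\S6]{Lan04}. Since $p>4n^2$, we get first $L_{\max}(\Omega_X)\le2n\mu$ and then $L_{\min}(\cF)\ge\mu/2$. So $\cF\otimes\cF$ modulo torsion and $F^*\cF$ have minimal slope at least $\mu$, and they admit no nonzero map to $T_X/\cF$. Thus $\cF$ is a foliation, and
$$\mu\le-K_\cF\cdot H^{n-1}\le cK_X\cdot H^{n-1},$$
a contradiction.

If $K_X\equiv0$, then $\Omega_X$ is semistable of slope zero, and the same estimate gives $L_{\max}(\Omega_X)=0$. So $T_X$ is strongly semistable, and it satisfies Bogomolov's inequality \cite[Theorem~3.2]{Lan04}.
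\end{proof}

\section{Algebraic fiber spaces with singular fibers}\label{s7}

\begin{thm}\label{iitaka}
Let $f:X\to Y$ be a separable morphism between smooth projective varieties with $f_*\cO_X=\cO_Y$, and let $p>c(\dim X)$. Then assertions \textup{(1)--(3)} of Theorem~\ref{C} hold.
\end{thm}
\begin{proof}
We may assume that $K_Y$ and $K_{X_\eta}$ are pseudo-effective. Let $A$ and $A_Y$ be sufficiently ample divisors on $X$ and $Y$, and put $n=\dim X$.

(1) Suppose that $X$ has a free rational curve $\beta:\mathbb P^1\to X$. We may assume that it meets the smooth locus of $f$. Then $\beta^*f^*T_Y$ is generically globally generated, and hence globally generated. If $f\circ\beta$ is nonconstant, it is a free curve, which is impossible since $K_Y$ is pseudo-effective. So $f\circ\beta$ is constant. For every $\varepsilon>0$ there is $l$ such that $K_X+\varepsilon A+lf^*A_Y$ is big. It follows that $K_X\cdot\beta\ge0$, a contradiction.

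Thus Theorem~\ref{A} applies to $X$ and the foliation $\cF=\ker df$. Since $T_X/\cF\subseteq f^*T_Y$ has full rank, $K_{X/Y}-K_\cF$ is linearly equivalent to an effective divisor. Hence $cK_X+K_{X/Y}=(c+1)K_X-f^*K_Y$ is pseudo-effective.

For every pseudo-effective divisor $N$ we have $\Gamma(K_X+(n+1)A+N)\ne0$. This follows from \eqref{trace}, since $\Gamma(nqA)_\Bbbk$ surjects onto $\cO_x/\fm_x^{[q]}$ and $\Gamma(K_X+q(A+N))\ne0$ for $q\gg0$. Therefore adding a pseudo-effective divisor does not decrease $\kappa_\sigma$. Since $\kappa_\sigma$ is unchanged by taking multiples \cite[Lemma~4.4]{Eji22}, we obtain $\kappa_\sigma(X)\ge\kappa_\sigma(Y)$ and
\begin{equation}\label{add}
\kappa_\sigma(X)\ge\kappa_\sigma(K_X+lf^*K_Y)\qquad\text{for all }l\ge0.
\end{equation}

(2) There is $l\ge0$ such that $f_*\cO(m(K_X+lf^*K_Y)+A)$ is generically globally generated for all $m\ge1$. If $K_X$ is nef, we can take $l=0$ by \cite[Lemma~3.2]{Eji22}. In the other case, \cite[Theorem~1.6]{Eji22} says that $f_*\cO(mK_X+A)\otimes\cO(m(\dim Y+1)A_Y)$ is generically globally generated, and we use that $K_Y$ is big. It follows that
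\begin{multline*}
h^0\big(X,m(K_X+(l+1)f^*K_Y)+A+f^*A_Y\big)\\
\ge h^0(X_\eta,mK_{X_\eta}+A|_{X_\eta})\cdot h^0(Y,mK_Y+A_Y).
\end{multline*}
By Fujita's vanishing theorem, the first factor on the right is a polynomial in $m$ of degree $\kappa_\sigma(X_\eta)$. Now apply \eqref{add}.

(3) If $K_X$ is semi-ample, this follows from (2). Assume that $Y$ is of general type. If $K_{X_\eta}$ is big, then $K_X+lf^*K_Y$ is big for $l\gg0$, so $K_X$ is big by (1).

Finally, let $K_{X_\eta}$ be semi-ample, and put $t=\kappa(X_\eta)+\dim Y$. Flattening the relative Iitaka fibration gives a birational morphism $\pi:X'\to X$ and an equidimensional morphism $g:X'\to Z$ between normal projective varieties with $g_*\cO_{X'}=\cO_Z$ and $\dim Z=t$. A multiple of $\pi^*K_X$ is linearly equivalent to a $g$-vertical divisor $D$. Let $D_Z$ be the largest $\mathbb Q$-divisor with $g^*D_Z\le D$. It suffices to show that $D_Z$ is big.

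Let $e_1,\dots,e_r$ be a $k(Z)$-basis of the sections of $\pi^*A$ on the generic fiber of $g$. Write $u\in\Gamma(mD+\pi^*A)$ as $\sum a_ie_i$ with $a_i\in k(Z)$. Let $Q$ be a prime divisor on $Z$, and let $E$ be a component of $g^*Q$, of multiplicity $m_E$, that does not appear in $D-g^*D_Z$. The base change of $X'$ to the completion of $\cO_{Z,Q}$ is normal and connected, hence integral. So $\ord_E/m_E$ defines a norm on the span of the $e_i$ over the completed field. By the equivalence of norms,
$$\min_i\ord_Qa_i\ge\ord_E(u)/m_E-O(1)\ge-m\operatorname{coeff}_QD_Z-O(1),$$
with constants independent of $m$ and $u$. For all but finitely many $Q$, the $a_i$ are regular along $Q$, because $D$ has no component over $Q$ and the $e_i$ form a basis of $g_*\cO(\pi^*A)$ there. Thus there is a fixed divisor $G$ on $Z$ with
$$h^0(X',mD+\pi^*A)\le r\dim\Gamma(mD_Z+G)\qquad\text{for all }m\ge1.$$
By (2), the left side is at least a positive constant times $m^t$ for infinitely many $m$. Kodaira's lemma shows that $D_Z$ is big.
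\end{proof}

\end{document}
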